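\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,a4,times}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\loc{{\rm loc}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}


\begin{document}

\title[The optimal gap for non autonomous $(p,q)$-growth integrals]{Lipschitz regularity for non autonomous integrals\\ with $(p,q)$-growth: the optimal gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider scalar integral functionals
\[
\int_\Omega F(x,Dz)\,dx,\qquad \Omega\subset\R^n,\quad n\ge2,
\]
whose energy density is $p$-uniformly convex with $q$-growth in the gradient variable, and of class $W^{1,r}$, $n<r<\infty$, in $x$. We prove that locally bounded local minimizers are locally Lipschitz continuous whenever
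\[
q\le p+\Big(1-\frac nr\Big)\max\Big\{1,\frac{p-1}{n-1}\Big\},
\]
and we show by an explicit example that this bound is optimal for all $n$, $p$ and $r$. Neither radial structure nor upper bounds on $F_{\xi\xi}$ are required. The range contains the limit case $\frac qp=1+\frac1n-\frac1r$ of \cite{EMMP}, where minimizers are automatically bounded, and no logarithmic condition on the coefficients is needed. We also treat H\"older continuous coefficients, beyond the bound $\frac qp<1+\frac\alpha n$ of \cite{DFM25}.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the local boundedness of the gradient of scalar minimizers of
\begin{equation}\label{functional}
\int_\Omega F(x,Dz)\,dx,
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, is open and bounded and $F$ has $(p,q)$-growth in the sense of Marcellini \cite{M89,M91}. We refer to \cite{MR} for a survey of the subject. It has been known since \cite{ELM} that the admissible distance between $p$ and $q$ depends on the regularity of $x\mapsto F(x,\xi)$.

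When this map belongs to $W^{1,r}$ with $r>n$, Eleuteri, Marcellini and Mascolo \cite{EMM16} obtained Lipschitz regularity under the strict form of the inequality
\begin{equation}\label{oldgap}
\frac qp\le1+\frac1n-\frac1r .
\end{equation}
Together with Passarelli di Napoli, they reached equality in \cite[Theorem 1.2]{EMMP}. That result concerns densities $F(x,\xi)=\tilde F(x,|\xi|)$ whose $x$-derivatives lie in the smaller space $L^r\log^\epsilon L$, $\epsilon>0$, and its estimate is exponential in the energy. See \cite{DFM21,EP26} for more general growth conditions. For $\alpha$-H\"older coefficients and no structure assumption, De Filippis and Mingione \cite{DFM25} proved that minimizers of the relaxed functional have locally bounded, and in fact H\"older continuous, gradient if $\frac qp<1+\frac\alpha n$. This is the strict form of \eqref{oldgap} when $\alpha=1-\frac nr$.

The examples in \cite{ELM} show that these bounds are sharp as conditions on the ratio $q/p$, but they approach the threshold only for $p$ close to $n$. Our aim is to find the exact threshold for every $p$. It turns out to be larger than \eqref{oldgap} whenever $p\ne n$.

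Here are our assumptions. The density $F$ is a Carath\'eodory function, and there are exponents $1<p\le q$ and constants $\nu,\Lambda>0$, $\mu\in[0,1]$ such that
\begin{equation}\label{F1}
\xi\mapsto F(x,\xi)-\nu(\mu^2+|\xi|^2)^{\frac p2}\quad\text{is convex},
\end{equation}
\begin{equation}\label{F2}
0\le F(x,\xi)\le\Lambda(1+|\xi|)^q
\end{equation}
for a.e. $x\in\Omega$ and all $\xi\in\R^n$. In the first theorem $F(\cdot,\xi)$ is weakly differentiable for every $\xi$, with
\begin{equation}\label{F3}
|F_x(x,\xi)|\le h(x)(1+|\xi|)^q,\qquad h\in L^r_\loc(\Omega).
\end{equation}
Up to the values of the constants, these conditions follow from (1.3)--(1.6) of \cite{EMMP}. Indeed, \eqref{F1} follows from the lower bound on $F_{\xi\xi}$ assumed there, and \eqref{F3} follows by integrating the bound on $F_{\xi x}$, since $F(x,0)=0$ in that paper.

\begin{definition}
A function $u\in W^{1,1}_\loc(\Omega)$ is a local minimizer of \eqref{functional} if $F(x,Du)\in L^1_\loc(\Omega)$ and, for all $\varphi\in W^{1,1}(\Omega)$ with compact support in $\Omega$,
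\[
\int_{\supp\varphi}F(x,Du)\,dx\le\int_{\supp\varphi}F(x,Du+D\varphi)\,dx .
\]
\end{definition}

Our results are Theorems \ref{main}, \ref{sharp} and \ref{holder}. The first two identify the optimal gap for Sobolev coefficients.

\begin{theorem}\label{main}
Assume \eqref{F1}--\eqref{F3} with $n<r<\infty$ and
\begin{equation}\label{gap}
q\le p+\Big(1-\frac nr\Big)\max\Big\{1,\frac{p-1}{n-1}\Big\}.
\end{equation}
Let $u$ be a local minimizer of \eqref{functional}. If $\frac1p-\frac1q>\frac1{n-1}$, assume also that $u\in L^\infty_\loc(\Omega)$. Then $u\in W^{1,\infty}_\loc(\Omega)$, and for concentric balls $B_\rho\subset B_R\Subset\Omega$ with $\rho<R\le1$
\begin{equation}\label{estimate}
\|Du\|_{L^\infty(B_\rho)}\le G\Big(1+\frac{\osc_{B_R}u}{R-\rho}\Big).
\end{equation}
The nondecreasing function $G$ depends only on $n,p,q,r,\nu,\Lambda$ and $h|_{B_R}$. If the inequality \eqref{gap} is strict, then $G(t)=Ct^\beta$, where $\beta=\beta(n,p,q,r)$ and $C$ depends on $h$ only through $\|h\|_{L^r(B_R)}$.
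\end{theorem}

Condition \eqref{oldgap} implies both \eqref{gap} and $\frac1p-\frac1q<\frac1{n-1}$. Hence the Lipschitz regularity in \cite[Theorem 1.2]{EMMP} holds for all local minimizers with just $h\in L^r_\loc$, without radial structure and without upper bounds on $F_{\xi\xi}$. For $p\neq n$ that limit case lies strictly inside \eqref{gap}, so that \eqref{estimate} and Lemma \ref{bounded} give an estimate which is polynomial in the energy. If $p(p+1)\ge n-1$, and in particular if $n\le3$, no boundedness assumption is needed in the whole range \eqref{gap}. For instance, when $n=2$, $r=4$, $p=10$, condition \eqref{oldgap} reads $q\le12.5$, while \eqref{gap} reads $q\le14.5$.

The bound \eqref{gap} cannot be improved, even in the class considered in \cite{EMMP}.

\begin{theorem}\label{sharp}
Let $n\ge2$, $p>1$, $n<r\le\infty$, and let $q$ violate \eqref{gap}. Then there is a nonnegative $a\in W^{1,r}(B_1)$ such that the functional \eqref{functional} with $\Omega=B_1$ and
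\begin{equation}\label{example}
F(x,\xi)=\frac1p\Big[(1+|\xi|^2)^{\frac p2}-1\Big]+\frac{a(x)}q\Big[(1+|\xi|^2)^{\frac q2}-1\Big]
\end{equation}
has a bounded local minimizer which is not locally Lipschitz continuous.
\end{theorem}

We deduce Theorem \ref{main} from a result in which $F$ need not be differentiable in $x$. In place of \eqref{F3} we assume that, for all $x,y\in\Omega$ and $\xi\in\R^n$,
\begin{equation}\label{F4}
|F(x,\xi)-F(y,\xi)|\le\omega(|x-y|)(1+|\xi|)^q,\qquad \omega(t)\le Lt^\alpha,
\end{equation}
where $\omega$ is nondecreasing, $L>0$ and $\alpha\in(0,1]$.

\begin{theorem}\label{holder}
Assume \eqref{F1}, \eqref{F2}, \eqref{F4} and
\begin{equation}\label{gapH}
q\le p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\},
\end{equation}
together with one of the following conditions:
\begin{itemize}
\item[i)] the inequality \eqref{gapH} is strict;
\item[ii)] $\alpha<1$ and $\omega(t)=o(t^\alpha)$ as $t\to0$;
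\item[iii)] $\alpha<1$ and $p=n$.
\end{itemize}
Let $u$ be a local minimizer of \eqref{functional}, assumed locally bounded if $\frac1p-\frac1q>\frac1{n-1}$. Then $u\in W^{1,\infty}_\loc(\Omega)$, and \eqref{estimate} holds with $G$ depending only on $n,p,q,\nu,\Lambda,\alpha,L,\omega$. In case {\rm i)}, $G(t)=Ct^\beta$ with $C=C(n,p,q,\nu,\Lambda,\alpha,L)$ and $\beta=\beta(n,p,q,\alpha)$.
\end{theorem}

Case i) enlarges the range of the Lipschitz estimate of \cite{DFM25} for every $p\ne n$, and it applies to the minimizers of \eqref{functional} itself, with no assumption on the Lavrentiev gap. Cases i) and iii) together cover the endpoint $\frac qp=1+\frac\alpha n$, except when $\alpha=1$ and $p=n$. By Theorem \ref{sharp} and Morrey's embedding, regularity fails beyond \eqref{gapH}. We leave open the cases of equality in \eqref{gapH} not covered by ii) or iii), and we do not treat the case $r=n$, $p=q$ of \cite[Theorem 1.3]{EMMP}.

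The right hand side of \eqref{gapH} is already known from the double phase density $|\xi|^p+a(x)|\xi|^q$, $a\in C^{0,\alpha}$. Balci, Diening and Surnachev \cite{BDS} showed that the Lavrentiev phenomenon may occur above it; see also \cite{BDS2}. For this density, bounded minimizers are regular if $q\le p+\alpha$ \cite{CM,BCM}. Very recently H\"ast\"o and Ok \cite{HO} identified the role of the H\"older exponent $\frac{p-n}{p-1}$ when $p>n$. They excluded the Lavrentiev phenomenon under \eqref{gapH} for radial doubling densities, and obtained the regularity of double phase minimizers under the strict inequality. However, the double phase density has a bounded ellipticity ratio, while ours need not. Without this property, the closest results known to us concern bounded minimizers. They give $Du\in L^s_\loc$ for all finite $s$ if $p\le n$ and $q<p+\alpha\min\{1,\frac p2\}$ \cite{DFM25}, and Lipschitz continuity for radial densities with Sobolev coefficients if $2\le p\le q<p+1-\max\{\frac nr,\frac{p+2}r\}$ \cite{EP25}.

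The proof of Theorem \ref{holder} has three parts.
\begin{itemize}
\item We compare a $C^1$ minimizer with its translates along a compactly supported flow. This gives a Caccioppoli type inequality on the level sets of its difference quotients.
\item We use this inequality to pass from the quotient of step $2t$ to that of step $t$, and we sum over dyadic steps. This gives the \emph{a priori} estimate. In the case of equality the argument is run twice, first in $L^s$ and then in $L^\infty$.
\item We approximate the minimizer in energy, regularize $F$ and pass to the limit.
\end{itemize}
The main novelty is in the first two parts, which use neither the Euler--Lagrange equation nor estimates for frozen functionals. Comparison with translates is classical for autonomous integrals (see \cite{Sta}). The gain of integrability through second order differences was used in \cite{DFM25}, following Besov space methods such as those of \cite{BL}.

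\section{Preliminary results}

The letter $C$ stands for a positive constant which may change from line to line. Unless otherwise stated it depends only on $n,p,q,\nu,\Lambda$, and it never depends on $\mu$. We set
\begin{equation}\label{gammastar}
\gamma_*=\max\Big\{0,\frac{p-n}{p-1}\Big\},\qquad \bar p=\max\{p,2\},
\end{equation}
so that \eqref{gapH} is equivalent to $(1-\gamma_*)(q-p)\le\alpha$.

The convex function in \eqref{F1} is bounded for $|\xi|\le1$, so it is at least $-C(1+|\xi|)$. Therefore
\begin{equation}\label{growth}
F(x,\cdot)\ \text{is convex},\qquad \big(C^{-1}|\xi|^p-C\big)_+\le F(x,\xi)\le C(1+|\xi|)^q .
\end{equation}
Convexity and growth give
\begin{equation}\label{lip}
|F(x,\xi)-F(x,\xi')|\le C(1+|\xi|+|\xi'|)^{q-1}|\xi-\xi'| .
\end{equation}
By \eqref{F1} and the usual uniform convexity of $(\mu^2+|\xi|^2)^{p/2}$,
\begin{equation}\label{midpoint}
\begin{split}
F(x,\xi)+F(x,\xi')-2F\Big(x,\frac{\xi+\xi'}2\Big)&\ge C^{-1}(\mu^2+|\xi|^2+|\xi'|^2)^{\frac{p-2}2}|\xi-\xi'|^2\\
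&\ge C^{-1}(1+|\xi|+|\xi'|)^{p-\bar p}|\xi-\xi'|^{\bar p}.
\end{split}
\end{equation}
For $0<\ell\le1$, minimality and conditions \eqref{F1}, \eqref{F2}, \eqref{F4} are preserved by the scaling
\begin{equation}\label{scaling}
u\mapsto \ell^{-1}u(x_0+\ell\,\cdot),\qquad F\mapsto F(x_0+\ell\,\cdot,\cdot).
\end{equation}

We need two classical lemmas. The first is \cite[Lemma 6.1]{Giusti}, and the second is a form of the De Giorgi--Stampacchia truncation argument.

\begin{lemma}\label{iteration}
Let $f:[R_1,R_2]\to[0,\infty)$ be bounded, and let $A,\beta>0$. If $f(\rho)\le\frac12f(R)+A(R-\rho)^{-\beta}$ whenever $R_1\le\rho<R\le R_2$, then $f(R_1)\le C(\beta)A(R_2-R_1)^{-\beta}$.
\end{lemma}

\begin{lemma}\label{level}
Let $B$ be a ball, $b>0$ and $0\le w\in W^{1,1}_0(B)$. If $\int_{\{w>k\}}|Dw|\,dx\le b\,|\{w>k\}|$ for all $k\ge0$, then $w\le C(n)\,b\,|\{w>0\}|^{1/n}$ a.e.
\end{lemma}

\begin{proof}
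Let $I(k)=\int_B(w-k)_+\,dx$, so that $-I'(k)=|\{w>k\}|$ for a.e. $k$. The H\"older and Sobolev inequalities give $I(k)\le C(n)b\,|\{w>k\}|^{1+1/n}$. Thus $(I^{1/(n+1)})'\le-c(n)b^{-n/(n+1)}$ a.e. on $\{I>0\}$. Hence $I$ vanishes beyond $C(n)b^{n/(n+1)}I(0)^{1/(n+1)}$, and this number is at most $C(n)b\,|\{w>0\}|^{1/n}$.
\end{proof}

In the rest of this section we use only \eqref{growth}. This condition is preserved when $F(x,\xi)$ is replaced by $F(x,-\xi)$, or by $F(x,\xi+z)$ with $|z|\le1$.

Suppose that $v$ minimizes \eqref{functional} on a ball $B_R$ for its own bounded boundary values. Comparison with $\min\{v,k\}$ gives $\int_{\{v>k\}}|Dv|^p\,dx\le C|\{v>k\}|$ for $k\ge\sup_{\partial B_R}v$, and likewise for $-v$. H\"older's inequality and Lemma \ref{level} then yield
\begin{equation}\label{maxprinciple}
\osc_{B_R}v\le\osc_{\partial B_R}v+CR .
\end{equation}

\begin{lemma}\label{cacc0}
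Let $u$ be a local minimizer and let $\zeta:\Omega\to[0,1]$ be Lipschitz with compact support. Let $T:\R\to\R$ be continuous and piecewise affine, with $0\le T'\le1$ and $T=0$ on $\{T'=0\}$. Then
\[
\int\zeta^qT'(u)|Du|^p\,dx\le C\int\zeta^qT'(u)\,dx+C\int_{\{T'(u)>0\}}T'(u)^{1-q}|T(u)|^q|D\zeta|^q\,dx .
\]
At the corners of $T$, the symbol $T'$ denotes the smaller one-sided derivative.
\end{lemma}

\begin{proof}
Put $\varphi=-\zeta^qT(u)$ and $\theta=\zeta^qT'(u)\in[0,1]$. We have $D\varphi=0$ a.e. on $\{\theta=0\}$. On $\{\theta>0\}$,
\[
Du+D\varphi=(1-\theta)Du+\theta Y,\qquad Y=-\frac{q\,T(u)D\zeta}{\zeta\,T'(u)} .
\]
Minimality and convexity give $\int\theta F(x,Du)\,dx\le\int_{\{\theta>0\}}\theta F(x,Y)\,dx$, and we conclude by \eqref{growth}.
\end{proof}

The exponent in the next lemma, and the idea of adapting the cut-off function to $u$ on spheres, are taken from Hirsch and Sch\"affner \cite{HS}. We include a proof under our assumptions.

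\begin{lemma}\label{bounded}
If $\frac1p-\frac1q\le\frac1{n-1}$, every local minimizer $u$ is locally bounded. If the inequality is strict, there is $\beta=\beta(n,p,q)$ such that, for $B_R\Subset\Omega$ and $R\le1$,
\[
\osc_{B_{R/2}}u\le CR\Big(1+R^{-n}\int_{B_R}|Du|^p\,dx\Big)^\beta .
\]
\end{lemma}

\begin{proof}
We may suppose that $R=1$ and that $u$ has zero mean on $B_1$. Fix a finite $m\ge q$ with $m>p$ and $\frac1p-\frac1m\le\frac1{n-1}$, taking $m>q$ in the strict case. For $k\ge1$ and $j\ge0$ set
\begin{gather*}
k_j=(2-2^{-j})k,\qquad R_j=\frac12+2^{-j-1},\\
v_j=\frac{(u-k_j)_+}k,\qquad J_j=\int_{B_{R_j}}(v_j^p+|Dv_j|^p)\,dx .
\end{gather*}
Let $U$ be the set of $s\in(R_{j+1},R_j)$ for which $\int_{\partial B_s}(v_j^p+|Dv_j|^p)\le2^{j+3}J_j$. Then $|U|\ge2^{-j-3}$, and the Sobolev inequality on spheres gives $\int_{\partial B_s}v_j^m\le C^{j+1}J_j^{m/p}$ for a.e. $s\in U$.

We apply Lemma \ref{cacc0} with $T(s)=(s-k_{j+1})_+$ and $\zeta(x)=|U\cap(|x|,\infty)|/|U|$. Since $v_j>2^{-j-1}$ on $A=B_{R_j}\cap\{u>k_{j+1}\}$, we find
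\begin{align*}
J_{j+1}&\le Ck^{q-p}\int_Av_j^q|D\zeta|^q\,dx+C\int_A(1+v_j^p)\,dx\\
&\le C^{j+1}\Big(k^{q-p}\int_U\int_{\partial B_s}v_j^m\,d\mathcal H^{n-1}ds+\int_{B_{R_j}}v_j^{p(1+\frac1n)}\,dx\Big)\\
&\le C^{j+1}\Big(k^{q-p}J_j^{\frac mp}+J_j^{1+\frac1n}\Big).
\end{align*}
By induction, $J_j\to0$ geometrically provided $J_0$ and $k^{q-p}J_0^{m/p-1}$ are below a small constant. In that case $u\le2k$ in $B_{1/2}$. With $N_k=\|(u-k)_+\|_{W^{1,p}(B_1)}$, these two quantities equal $(N_k/k)^p$ and $k^{q-m}N_k^{m-p}$. Both tend to zero as $k\to\infty$. If $m>q$, they are small for $k=C(1+\int_{B_1}|Du|^p\,dx)^\beta$, by Poincar\'e's inequality. The same argument applies to $-u$.
\end{proof}

We conclude with two moduli of continuity, valid for every $q$. As recalled above, the exponent $\gamma_*$ was brought into this subject in \cite{HO}, where $C^{0,\gamma_*}$ regularity is obtained for weak subsolutions. The version below uses only minimality and \eqref{growth}. Part (b) is Lebesgue's classical argument for monotone functions.

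\begin{lemma}\label{moduli}
Let $u$ be a local minimizer in $B_5$ with $\osc_{B_5}u\le K$, where $K\ge1$.
\begin{itemize}
\item[(a)] For a suitable representative of $u$ and distinct $x,y\in B_4$,
\[
|u(x)-u(y)|\le CK^{\frac{q-1}{p-1}}|x-y|^{\gamma_*}.
\]
\item[(b)] If $p=n$ and $u\in C^1(B_5)$, then $\osc_{B_t(x)}u\le CK^{q/n}|\log t|^{-1/n}$ for $x\in B_3$ and $0<t<1$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a cut-off function $\zeta\in C_0^\infty(B_5)$ with $\zeta=1$ on $B_4$.

(a) There is nothing to prove if $p\le n$, so let $p>n$; then $u$ is continuous. Take $x_0,y\in B_4$ and put $\delta=\frac12|u(y)-u(x_0)|\le K$. We may suppose $\delta>|y-x_0|$. For $z\in B_1$ let
\[
u_z(x)=u(x)-u(x_0)-z\cdot(x-x_0).
\]
For fixed $x\ne x_0$, the set of $z\in B_1$ with $|u_z(x)|<\delta$ has measure at most $C\delta/|x-x_0|$. This is integrable in $x$ because $n\ge2$. By Fubini's theorem we can choose $z$ so that $E=B_5\cap\{|u_z|<\delta\}$ satisfies $|E|\le C\delta$.

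The function $u_z$ is a local minimizer for $F(x,\xi+z)$, and $|u_z|\le11K$. Let $T_\delta$ be the truncation at the levels $\pm\delta$, and let $T(s)=\frac12(T_\delta(s)+\delta s/K)$. Then $|T(u_z)|\le6\delta$. Moreover $\frac12\le T'(u_z)\le1$ on $E$, and $T'(u_z)=\frac\delta{2K}$ elsewhere. Lemma \ref{cacc0} gives
\[
\int_{B_4}|DT_\delta(u_z)|^p\,dx\le C(|E|+\delta)+CK^{q-1}\delta\le CK^{q-1}\delta .
\]
Since $u_z(x_0)=0$ and $|u_z(y)|\ge\delta$, Morrey's inequality for $T_\delta(u_z)$ yields $\delta^p\le C|y-x_0|^{p-n}K^{q-1}\delta$. This proves (a).

(b) Lemma \ref{cacc0} with $T(s)=s-u(0)$ gives $\int_{B_4}|Du|^n\,dx\le CK^q$. For $t<s<\sqrt t$, by \eqref{maxprinciple} and Morrey's inequality on $\partial B_s(x)$,
\[
\big(\osc_{B_t(x)}u-C\sqrt t\big)_+^n\le Cs\int_{\partial B_s(x)}|Du|^n\,d\mathcal H^{n-1}.
\]
It remains to divide by $s$ and to integrate over $(t,\sqrt t)$.
\end{proof}

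\section{A Caccioppoli type inequality for difference quotients}\label{sec:cacc}

In this section $F$ satisfies \eqref{F1}, \eqref{F2}, \eqref{F4} in $B_5$, and $u\in C^1(B_5)$ is a local minimizer. No bound on $q-p$ is required.

Fix a unit vector $e$ and radii $0<\rho<R\le3$ with $d:=R-\rho\le1$. Choose $\eta\in C_0^\infty(B_R)$ with $0\le\eta\le1$, $\eta=1$ on $B_\rho$ and $|D\eta|\le2/d$. Let $(\Phi_t)_{t\in\R}$ be the flow of the vector field $\eta e$. Each $\Phi_t$ is a diffeomorphism of $B_R$ which is the identity outside $\supp\eta$, and $|\Phi_t(x)-x|\le|t|$. By Gronwall's lemma, for $|t|\le d$,
\begin{equation}\label{flow}
|D\Phi_t-I|+|(D\Phi_t)^{-1}-I|+|\det D\Phi_t-1|\le C\frac{|t|}d,\qquad \det D\Phi_t\ge C^{-1}.
\end{equation}
For $t>0$ we define
\[
w_t=\frac{u\circ\Phi_t-u}t\in C^1_0(B_R).
\]
Then $w_t\to D_eu$ in $B_\rho$ as $t\to0$. For $M\ge1$ we also set
\begin{equation}\label{eps}
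\varepsilon(t,M)=\Big[\Big(\omega(t)+\frac td\Big)M^{q-p}\Big]^{1/\bar p}.
\end{equation}

\begin{lemma}\label{cacc}
For $0<t\le d$, $k\ge0$ and $M\ge1$,
\begin{equation}\label{Caccioppoli}
t\int_{\{w_t>k\}}|Dw_t|\,dx\le CM\varepsilon(t,M)\int_{\{w_t>k\}}\Big(1+\frac{|Du|+|Du|\circ\Phi_t}M\Big)^q dx .
\end{equation}
\end{lemma}

\begin{proof}
By a change of variables, $v=u\circ\Phi_t$ is a local minimizer for the density
\[
F^t(x,\xi)=F\big(\Phi_t(x),(D\Phi_t(x))^{-T}\xi\big)\det D\Phi_t(x).
\]
Put $\sigma=\omega(t)+t/d$. From \eqref{F2}, \eqref{F4}, \eqref{lip} and \eqref{flow} we get
\begin{equation}\label{close}
|F^t(x,\xi)-F(x,\xi)|\le C\sigma(1+|\xi|)^q .
\end{equation}
Let $E=\{w_t>k\}$ and $\varphi=\frac12(v-u-kt)_+$. The function $\varphi$ is Lipschitz with compact support in $B_R$, and $D\varphi=0$ a.e. outside $E$. On $E$, both $u+\varphi$ and $v-\varphi$ have gradient $\frac12(Du+Dv)$. The minimality of $u$ and of $v$ gives
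\begin{align*}
\int_EF(x,Du)\,dx&\le\int_EF\Big(x,\frac{Du+Dv}2\Big)dx,\\
\int_EF^t(x,Dv)\,dx&\le\int_EF^t\Big(x,\frac{Du+Dv}2\Big)dx .
\end{align*}
We add these inequalities and use \eqref{close} and \eqref{midpoint}. With $W=1+|Du|+|Dv|$, we obtain
\[
\int_EW^{p-\bar p}|Dv-Du|^{\bar p}\,dx\le C\sigma\int_EW^q\,dx .
\]
Let $J$ denote the integral on the right hand side of \eqref{Caccioppoli}. Since $|Dv|\le C|Du|\circ\Phi_t$, we have $\int_EW^s\,dx\le CM^sJ$ for $0\le s\le q$. As $0\le\frac{\bar p-p}{\bar p-1}<1$, H\"older's inequality yields
\begin{align*}
\int_E|Dv-Du|\,dx&\le\Big(C\sigma\int_EW^q\,dx\Big)^{\frac1{\bar p}}\Big(\int_EW^{\frac{\bar p-p}{\bar p-1}}\,dx\Big)^{1-\frac1{\bar p}}\\
&\le C\sigma^{\frac1{\bar p}}M^{1+\frac{q-p}{\bar p}}J .
\end{align*}
This is \eqref{Caccioppoli}, because $Dv-Du=tDw_t$.
\end{proof}

The left hand side of \eqref{Caccioppoli} controls the effect of halving the step.

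\begin{lemma}\label{twosteps}
For $0<t\le d$ and $k\ge0$,
\[
\int_{B_R}(w_t-k)_+\,dx\le\int_{B_R}(w_{2t}-k)_+\,dx+Ct\int_{\{w_t>k\}}|Dw_t|\,dx .
\]
\end{lemma}

\begin{proof}
Since $\Phi_{2t}=\Phi_t\circ\Phi_t$, we have $w_{2t}=\frac12(w_t+w_t\circ\Phi_t)\ge\min\{w_t,w_t\circ\Phi_t\}$. Hence $f=(w_t-k)_+$ satisfies
\[
f\le\min\{f,f\circ\Phi_t\}+|f\circ\Phi_t-f|\le(w_{2t}-k)_++\int_0^t|Df|\circ\Phi_s\,ds\qquad\text{a.e.}
\]
We integrate over $B_R$ and change variables using \eqref{flow}.
\end{proof}

\section{The a priori estimate}

We now bound the gradient of a $C^1$ minimizer in terms of its oscillation.

\begin{theorem}\label{apriori}
Let $F$ satisfy the assumptions of Theorem \ref{holder} in $B_5$, and let $u\in C^1(B_5)$ be a local minimizer with $\osc_{B_5}u\le K$, where $K\ge1$. Then
\[
\|Du\|_{L^\infty(B_1)}\le G(K),
\]
with a function $G$ as in Theorem \ref{holder}.
\end{theorem}

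\begin{proof}
We use the notation of Section \ref{sec:cacc}.

\medskip
\noindent{\bf Step 1: from H\"older to Lipschitz continuity.} Suppose that, for some $H\ge1$ and $\gamma\in[0,1)$,
\begin{equation}\label{sub}
|u(x)-u(y)|\le H|x-y|^\gamma\quad\text{for distinct }x,y\in B_2,\qquad(1-\gamma)(q-p)<\alpha .
\end{equation}
We claim that
\begin{equation}\label{claim1}
\|Du\|_{L^\infty(B_1)}\le CH^\beta,\qquad\beta=\beta(p,q,\alpha,\gamma).
\end{equation}
In this step the constants may also depend on $L,\alpha,\gamma$.

Let $1\le\rho<R\le2$, $M=1+\|Du\|_{L^\infty(B_R)}$ and $S(t)=\max_{B_R}w_t\ge0$. Fix $0<t\le d$ and put $I(k)=\int_{B_R}(w_t-k)_+\,dx$. By Lemmas \ref{cacc} and \ref{twosteps} there is a number $b=CM\varepsilon(t,M)$ such that
\begin{align}
t\int_{\{w_t>k\}}|Dw_t|\,dx&\le b\,|\{w_t>k\}|&&\text{for }k\ge0,\label{first}\\
I(k)&\le b\,|\{w_t>k\}|&&\text{for }k\ge S(2t).\label{second}
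\end{align}
Inequality \eqref{second} shows that $I(S(2t))\le b|B_2|$ and that $I'\le-I/b$ a.e. beyond $S(2t)$. Therefore, at the level $k_1=S(2t)+nb\log\frac1t$, we have $I(k_1)\le b|B_2|t^n$. By Chebyshev's inequality,
\[
|\{w_t>k_1+b\}|\le|B_2|t^n .
\]
By \eqref{first}, Lemma \ref{level} applies to $(w_t-k_1-b)_+$ with $b/t$ in place of $b$. It gives $S(t)\le k_1+Cb$, that is,
\begin{equation}\label{increment}
S(t)\le S(2t)+CM\varepsilon(t,M)\Big(1+\log\frac1t\Big).
\end{equation}

Let $\alpha'$ be the midpoint of $(1-\gamma)(q-p)$ and $\alpha$. Since $\omega(t)+t/d\le(L+1)t^\alpha/d$, the last term in \eqref{increment} is at most $CM(t^{\alpha'}M^{q-p}/d)^{1/\bar p}$. Given $0<t_0\le d$, we sum \eqref{increment} over $t=2^{-j}t_0$, $j\ge1$. As $S(t_0)\le Ht_0^{\gamma-1}$ by \eqref{sub}, and as $e$ is arbitrary, we obtain
\[
\|Du\|_{L^\infty(B_\rho)}\le Ht_0^{\gamma-1}+CM\Big(\frac{t_0^{\alpha'}M^{q-p}}d\Big)^{1/\bar p}.
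\]
We choose $t_0=(c\,d\,M^{p-q})^{1/\alpha'}\le d$, with $c\in(0,1)$ so small that the last term is at most $M/4$. Setting $\theta=(1-\gamma)(q-p)/\alpha'<1$ and using Young's inequality, we find
\[
1+\|Du\|_{L^\infty(B_\rho)}\le\frac M4+CHd^{-\frac1{\alpha'}}M^\theta\le\frac M2+C\big(Hd^{-\frac1{\alpha'}}\big)^{\frac1{1-\theta}}.
\]
Lemma \ref{iteration} now gives \eqref{claim1}.

\medskip
\noindent{\bf Step 2: higher integrability in the case of equality.} Assume that $(1-\gamma_*)(q-p)=\alpha<1$, and let $s=q+\frac n{1-\gamma_*}$. We claim that there is $\delta_0=\delta_0(n,p,q,\nu,\Lambda)>0$ with the following property. Suppose that $L_0,H_0,\tau>0$ satisfy $L_0H_0^{q-p}\le\delta_0$ and that, for $0<t\le\tau$,
\begin{equation}\label{small}
\omega(t)\le L_0t^\alpha,\qquad |u(x)-u(y)|\le H_0t^{\gamma_*}\quad\text{if }x,y\in B_3,\ |x-y|\le t .
\end{equation}
Then
\begin{equation}\label{claim2}
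\|Du\|_{L^s(B_2)}\le C_* .
\end{equation}
Here constants denoted by $C_*$ may also depend on $L_0,H_0,\tau$, while those denoted by $C$ do not.

Let $2\le\rho<R\le3$. To a level $k$ we associate the step $t_k=(H_0/k)^{1/(1-\gamma_*)}$. There is $k_0=C_*d^{-1/(1-\alpha)}\ge1$ such that
\[
t_k\le\min\big\{\tau,\ d,\ (L_0d)^{\frac1{1-\alpha}}\big\}\qquad\text{for all }k\ge k_0 .
\]
Fix $k\ge k_0$. For $t\le t_k$ we have $\omega(t)+t/d\le2L_0t^\alpha$. Moreover $t_k^\alpha k^{q-p}=H_0^{q-p}$. From \eqref{small} and \eqref{eps} we therefore get
\begin{equation}\label{start}
w_{t_k}\le k,\qquad \varepsilon(2^{-j}t_k,k)\le(2^{1-j\alpha}\delta_0)^{1/\bar p}\quad\text{for }j\ge1 .
\end{equation}

We next estimate the integral on the right hand side of \eqref{Caccioppoli} for $M=k$. Define $U=(|Du|/k)^q$ on $B_R\cap\{|Du|>k/2\}$, and $U=0$ elsewhere. Then $|Du|\le\frac k2+2^{q-1}kU$ in $B_R$. Since $w_t\le\frac1t\int_0^t|Du|\circ\Phi_{t'}\,dt'$, on the set $\{w_t>k\}$ we have $1\le\frac{2^q}t\int_0^tU\circ\Phi_{t'}\,dt'$. By \eqref{flow}, it follows that $|\{w_t>k\}|\le C\int U\,dx$ for $t\le d$. Consequently
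\begin{align*}
\int_{\{w_t>k\}}\Big(1+\frac{|Du|+|Du|\circ\Phi_t}k\Big)^qdx&\le C\int_{\{w_t>k\}}(1+U+U\circ\Phi_t)\,dx\\
&\le C\int U\,dx .
\end{align*}
Lemmas \ref{cacc} and \ref{twosteps} now give
\[
\int_{B_R}(w_t-k)_+\,dx\le\int_{B_R}(w_{2t}-k)_+\,dx+Ck\,\varepsilon(t,k)\int U\,dx .
\]
We sum over $t=2^{-j}t_k$, $j\ge1$. By \eqref{start} and Fatou's lemma,
\begin{equation}\label{goodlambda}
\int_{B_\rho}(D_eu-k)_+\,dx\le C\delta_0^{1/\bar p}\,k^{1-q}\int_{B_R\cap\{|Du|>k/2\}}|Du|^q\,dx\qquad\text{for }k\ge k_0 .
\end{equation}

We multiply \eqref{goodlambda} by $k^{s-2}$ and integrate over $(k_0,\infty)$. On the left we use that $\int_{k_0}^\infty k^{s-2}(z-k)_+\,dk\ge c(s)z^s$ for $z\ge2k_0$. On the right we use Fubini's theorem and $s>q$. Summing over the $2n$ vectors $e=\pm e_i$, we arrive at
\[
\int_{B_\rho}|Du|^s\,dx\le C\delta_0^{1/\bar p}\int_{B_R}|Du|^s\,dx+C_*(R-\rho)^{-\frac s{1-\alpha}} .
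\]
We fix $\delta_0$ so that $C\delta_0^{1/\bar p}\le\frac12$. Then \eqref{claim2} follows from Lemma \ref{iteration}.

\medskip
\noindent{\bf Step 3: conclusion.} In case i), Lemma \ref{moduli}(a) gives \eqref{sub} with $\gamma=\gamma_*$ and $H=CK^{(q-1)/(p-1)}$. Then \eqref{claim1} is the desired estimate.

In the remaining cases we may assume equality in \eqref{gapH}, and we check the hypotheses of Step 2. In case ii) we take $H_0=CK^{(q-1)/(p-1)}$ from Lemma \ref{moduli}(a), and $L_0=\delta_0H_0^{p-q}$. A suitable $\tau$ exists because $\omega(t)=o(t^\alpha)$. In case iii) we have $\gamma_*=0$, and we take $L_0=L$ and $H_0=(\delta_0/L)^{1/(q-p)}$. A suitable $\tau$ is provided by Lemma \ref{moduli}(b).

In both cases $L_0,H_0,\tau$ depend only on $K$ and on the data. By \eqref{claim2} and Morrey's inequality, \eqref{sub} holds with $\gamma=1-\frac ns>\gamma_*$ and $H=C_*$. Step 1 then bounds $\|Du\|_{L^\infty(B_1)}$ in terms of $K$ and the data. The best such bound $G(K)$ is nondecreasing in $K$.
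\end{proof}

\section{The approximation}

To remove the assumption $u\in C^1$ we need two lemmas. In both, $F$ satisfies the assumptions of Theorem \ref{holder} in $B_6$. The first follows the mollification method of \cite{ELM,BCM,BGS,HO}. We argue with a supporting hyperplane, so that no radial structure or doubling condition is needed.

\begin{lemma}\label{energy}
Let $u$ be a bounded local minimizer in $B_6$, and let $u_\epsilon=u*\phi_\epsilon$ be its standard mollifications. Then
\[
\lim_{\epsilon\to0}\int_{B_5}F(x,Du_\epsilon)\,dx=\int_{B_5}F(x,Du)\,dx .
\]
\end{lemma}

\begin{proof}
Here constants may depend on $u$ and $L$. Fix $x\in B_5$ and $\epsilon<\frac12$, and put $\xi_0=Du_\epsilon(x)$, $m=1+|\xi_0|$. Lemma \ref{moduli}(a), applied on small balls through \eqref{scaling}, implies $m\le C\epsilon^{\gamma_*-1}$. Hence $\omega(\epsilon)m^{q-p}\le C$ by \eqref{gapH}.

Let $z$ be a subgradient of $F(x,\cdot)$ at $\xi_0$. For $y\in B_\epsilon(x)$ consider the convex function
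\[
g(\xi)=F(y,\xi_0+\xi)-F(x,\xi_0)-z\cdot\xi .
\]
By \eqref{F4}, $g(0)\le\omega(\epsilon)m^q$, and $g(\xi)\ge-\omega(\epsilon)(2m)^q$ for $|\xi|\le m$. Convexity along rays gives, for all $\xi\in\R^n$,
\[
g(\xi)\ge-C\omega(\epsilon)m^{q-1}(m+|\xi|)\ge-Cm^{p-1}(m+|\xi|).
\]
We take $\xi=Du(y)-\xi_0$ and integrate against $\phi_\epsilon(x-y)\,dy$. The term $z\cdot\xi$ has zero average, and $m\le1+(|Du|*\phi_\epsilon)(x)$. By Jensen's inequality,
\[
F(x,Du_\epsilon(x))\le\Big(\big[F(\cdot,Du)+C(1+|Du|)^p\big]*\phi_\epsilon\Big)(x).
\]
The right hand side converges in $L^1(B_5)$, while the left hand side is nonnegative and converges a.e. to $F(x,Du)$. The generalized dominated convergence theorem concludes the proof.
\end{proof}

\begin{lemma}\label{smooth}
There are smooth functions $F_j$ on $\overline B_5\times\R^n$ such that
\begin{itemize}
\item[(a)] $F_j\ge F$, and $F_j\to F$ uniformly on compact sets;
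\item[(b)] $F_j$ satisfies \eqref{F1} with the same $\nu$ and some $\mu_j\in(0,1]$, \eqref{F2} with a constant $C(q,\nu,\Lambda)$, and \eqref{F4} with $2^q\omega$ and $2^qL$;
\item[(c)] for some constants $C_j$, we have $|(F_j)_{\xi x}|\le C_j$ and
\[
C_j^{-1}(1+|\xi|)^{q-2}I\le(F_j)_{\xi\xi}\le C_j(1+|\xi|)^{q-2}I .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $P(\xi)=2^q\Lambda(1+|\xi|^2)^{q/2}$ and
\[
Q_j(x,\xi)=\max\big\{F(x,\xi)-\nu(\mu^2+|\xi|^2)^{\frac p2},\ P(\xi)-j\big\}.
\]
This function is continuous, convex in $\xi$, not larger than $P$, and satisfies \eqref{F4}. On any bounded set of $\xi$ it equals the first entry of the maximum when $j$ is large. Moreover there is $R_j$ such that $Q_j=P-j$ for $|\xi|\ge R_j$.

Let $\tilde Q_j$ be the mollification of $Q_j$ in $(x,\xi)$ by an even kernel of radius $\delta_j<1/j$. We choose $\delta_j$ so small that $|\tilde Q_j-Q_j|\le1/j$ for $x\in\overline B_5$ and $|\xi|\le R_j+j$. For larger $|\xi|$, Jensen's inequality gives $\tilde Q_j\ge Q_j$. We set $\mu_j=\max\{\mu,\delta_j\}$ and
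\[
F_j(x,\xi)=\tilde Q_j(x,\xi)+\nu(\mu_j^2+|\xi|^2)^{\frac p2}+\frac1j .
\]
Properties (a) and (b) follow from the construction. Property (c) holds for bounded $\xi$ because $F_j$ is smooth and $\mu_j>0$. It holds for large $\xi$ because there $\tilde Q_j$ is the mollification of $P-j$.
\end{proof}

We shall use the classical fact that a bounded $W^{1,q}$ minimizer for a smooth density satisfying (c) is of class $C^1$ in the interior; see \cite[Chapter 4]{LU} or \cite[Chapter 8]{Giusti}.

\begin{proof}[Proof of Theorem \ref{holder}]
The minimizer $u$ is locally bounded, either by assumption or by Lemma \ref{bounded}. We apply \eqref{scaling} with an arbitrary $x_0\in B_\rho$ and $\ell=(R-\rho)/7$, so that only the restrictions of $F$ and $u$ to $B_R$ are involved. After renaming $G$, it suffices to bound $\|Du\|_{L^\infty(B_1)}$ in terms of $K$ for a local minimizer in $B_6$ with $\osc_{B_6}u\le K$, $K\ge1$.

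Let $u^j=u*\phi_{1/j}$. Each $Du^j$ is bounded on $B_5$. By Lemmas \ref{energy} and \ref{smooth}(a), after passing to a subsequence of $(F_j)$ we have
\[
\int_{B_5}F_j(x,Du^j)\,dx\to\int_{B_5}F(x,Du)\,dx .
\]
Let $v_j$ minimize $\int_{B_5}F_j(x,Dv)\,dx$ in $u^j+W^{1,q}_0(B_5)$. Since $F_j$ has $q$-growth from below, $v_j$ is a local minimizer for $F_j$. By \eqref{maxprinciple}, $\osc_{B_5}v_j\le K+C$, and hence $v_j\in C^1(B_5)$. Theorem \ref{apriori} and Lemma \ref{smooth}(b) give
\begin{equation}\label{uniform}
\|Dv_j\|_{L^\infty(B_1)}\le G(K+C),
\end{equation}
with $G$ independent of $j$. Furthermore,
\[
\int_{B_5}F(x,Dv_j)\,dx\le\int_{B_5}F_j(x,Dv_j)\,dx\le\int_{B_5}F_j(x,Du^j)\,dx .
\]
By \eqref{growth}, a subsequence of $(v_j)$ converges weakly in $W^{1,p}(B_5)$ to some $v\in u+W^{1,p}_0(B_5)$. By lower semicontinuity, $\int_{B_5}F(x,Dv)\,dx\le\int_{B_5}F(x,Du)\,dx$.

If $v\ne u$, then \eqref{midpoint} shows that $\frac12(u+v)$ has strictly less energy than $u$ in $B_5$, which contradicts minimality. Hence $v=u$, and \eqref{uniform} passes to the limit.
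\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $B_R\Subset\Omega$ and let $\alpha=1-\frac nr\in(0,1)$. We apply Morrey's inequality to $F(\cdot,\xi)$, $\xi\in\mathbb Q^n$, on the convex sets $B_R\cap B_{2|x-y|}(x)$. This gives \eqref{F4} for all $x,y\in B_R$ outside a null set, with
\[
\omega(t)=C(n,r)\,t^\alpha\sup_{x\in B_R}\|h\|_{L^r(B_R\cap B_{2t}(x))},\qquad L=1+C(n,r)\|h\|_{L^r(B_R)}.
\]
By continuity the inequality extends to all $\xi$. It extends to all $x,y\in B_R$ after redefining $F$ for $x$ in the null set, which does not change the functional. Since $r<\infty$, the absolute continuity of the integral gives $\omega(t)=o(t^\alpha)$. Thus case ii) of Theorem \ref{holder} applies in $B_R$, and case i) applies if \eqref{gap} is strict.
\end{proof}

\section{The counterexample}

In the spirit of Meyers' example \cite{Mey}, we construct a homogeneous solution of a linear equation. We then read that equation as the Euler--Lagrange equation of \eqref{example}. The minimizer has a single singular point.

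\begin{proof}[Proof of Theorem \ref{sharp}]
By assumption $(1-\gamma_*)(q-p)>1-\frac nr$. Hence we can fix $\gamma\in(\gamma_*,1)$ with
\[
\sigma:=(1-\gamma)(q-p)>1-\frac nr .
\]
Since $\gamma>\gamma_*$, we have $(1-\gamma)(p-1)<n-1$, and so $(1-\gamma)p<n$. We define
\[
\kappa=\gamma\big[n-1-(1-\gamma)(p-1)\big]\in(0,n-1),\qquad m=\frac{n-1}\kappa-1>0,
\]
and, for $t\in[-1,1]$,
\[
g(t)=\frac t{\sqrt{1+mt^2}},\qquad\psi(t)=e^{\kappa mt^2/2},\qquad b(t)=(1+mt^2)^{\frac32}\psi(t).
\]
Then $bg'=\psi$ and $bg=t(1+mt^2)\psi$. Writing $t=x_n/|x|$, we set
\[
u(x)=|x|^\gamma g(t),\qquad A(x)=|x|^{(\gamma-1)(p-2)}\,b(t)\,Du(x).
\]
The function $u$ is bounded in $B_1$, and it is not Lipschitz continuous near the origin. Moreover
\[
|Du|^2=|x|^{2\gamma-2}\big(\gamma^2g^2+(1-t^2)g'^2\big)
\]
is comparable to $|x|^{2\gamma-2}$. Hence $u\in W^{1,p}(B_1)$ and $A\in L^{p/(p-1)}(B_1;\R^n)$.

In polar coordinates, for $x\ne0$,
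\begin{align*}
|x|^{1+(1-\gamma)(p-1)}\dive A&=\kappa\,bg+(1-t^2)(bg')'-(n-1)\,t\,bg'\\
&=t\psi\big[\kappa(1+mt^2)+\kappa m(1-t^2)-(n-1)\big]=0 .
\end{align*}
In addition, $\int_{\partial B_\epsilon}|A|\,d\mathcal H^{n-1}=O(\epsilon^{n-1-(1-\gamma)(p-1)})\to0$ as $\epsilon\to0$. Therefore $\dive A=0$ in $B_1$ in the sense of distributions.

In what follows, constants depend on $n,p,q,\gamma$. The function $V=(1+|Du|^2)^{1/2}$ is smooth in $B_1\setminus\{0\}$, is comparable to $|x|^{\gamma-1}$, and satisfies $|DV|\le C|x|^{\gamma-2}$. For a sufficiently large constant $N$, the function
\[
a(x)=\Big(N|x|^{(\gamma-1)(p-2)}b(t)-V^{p-2}\Big)V^{2-q},\qquad a(0)=0,
\]
satisfies $0\le a\le C|x|^\sigma$ and $|Da|\le C|x|^{\sigma-1}$. Since $\sigma>1-\frac nr$, we have $a\in W^{1,r}(B_1)$. For the density \eqref{example},
\[
F(x,Du)\le C|x|^{(\gamma-1)p}\in L^1(B_1),\qquad F_\xi(x,Du)=(V^{p-2}+aV^{q-2})Du=NA .
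\]

Finally, let $\varphi\in W^{1,1}(B_1)$ have compact support, and suppose that $u+\varphi$ has finite energy. Then $\varphi\in W^{1,p}_0(B_1)$, and by convexity
\[
\int_{B_1}\big[F(x,Du+D\varphi)-F(x,Du)\big]\,dx\ge N\int_{B_1}A\cdot D\varphi\,dx=0 .
\]
Thus $u$ is a local minimizer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDS} A.~Kh. Balci, L. Diening, M. Surnachev, \emph{New examples on Lavrentiev gap using fractals}, Calc. Var. Partial Differential Equations 59 (2020), Paper No. 180.

\bibitem{BDS2} A.~Kh. Balci, L. Diening, M. Surnachev, \emph{Scalar minimizers with maximal singular sets and lack of Meyers property}, arXiv:2312.15772.

\bibitem{BCM} P. Baroni, M. Colombo, G. Mingione, \emph{Regularity for general functionals with double phase}, Calc. Var. Partial Differential Equations 57 (2018), Paper No. 62.

\bibitem{BL} L. Brasco, E. Lindgren, \emph{Higher Sobolev regularity for the fractional $p$-Laplace equation in the superquadratic case}, Adv. Math. 304 (2017), 300--354.

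\bibitem{BGS} M. Bul\'{\i}\v{c}ek, P. Gwiazda, J. Skrzeczkowski, \emph{On a range of exponents for absence of Lavrentiev phenomenon for double phase functionals}, Arch. Ration. Mech. Anal. 246 (2022), 209--240.

\bibitem{CM} M. Colombo, G. Mingione, \emph{Bounded minimisers of double phase variational integrals}, Arch. Ration. Mech. Anal. 218 (2015), 219--273.

\bibitem{DFM21} C. De Filippis, G. Mingione, \emph{Lipschitz bounds and nonautonomous integrals}, Arch. Ration. Mech. Anal. 242 (2021), 973--1057.

\bibitem{DFM25} C. De Filippis, G. Mingione, \emph{The sharp growth rate in nonuniformly elliptic Schauder theory}, Duke Math. J. 174 (2025); arXiv:2401.07160.

\bibitem{EMM16} M. Eleuteri, P. Marcellini, E. Mascolo, \emph{Lipschitz estimates for systems with ellipticity conditions at infinity}, Ann. Mat. Pura Appl. 195 (2016), 1575--1603.

\bibitem{EMMP} M. Eleuteri, P. Marcellini, E. Mascolo, A. Passarelli di Napoli, \emph{On the interplay between $(p,q)$-growth and $x$-dependence of the energy integrand: a limit case}, arXiv:2602.12033.

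\bibitem{EP25} M. Eleuteri, A. Passarelli di Napoli, \emph{Lipschitz regularity for a priori bounded minimizers of integral functionals with nonstandard growth}, Potential Anal. 62 (2025), 535--562.

\bibitem{EP26} M. Eleuteri, A. Passarelli di Napoli, \emph{On the interplay between the anisotropy and the regularity of the coefficients in non autonomous problems}, arXiv:2611.27877.

\bibitem{ELM} L. Esposito, F. Leonetti, G. Mingione, \emph{Sharp regularity for functionals with $(p,q)$ growth}, J. Differential Equations 204 (2004), 5--55.

\bibitem{Giusti} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{HO} P. H\"ast\"o, J. Ok, \emph{Optimal approximation results for non-standard growth functionals in the super-dimensional case}, arXiv:2611.15428.

\bibitem{HS} J. Hirsch, M. Sch\"affner, \emph{Growth conditions and regularity, an optimal local boundedness result}, Commun. Contemp. Math. 23 (2021), 2050029.

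\bibitem{LU} O.~A. Ladyzhenskaya, N.~N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem{M89} P. Marcellini, \emph{Regularity of minimizers of integrals of the calculus of variations with non standard growth conditions}, Arch. Ration. Mech. Anal. 105 (1989), 267--284.

\bibitem{M91} P. Marcellini, \emph{Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions}, J. Differential Equations 90 (1991), 1--30.

\bibitem{Mey} N.~G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.

\bibitem{MR} G. Mingione, V. R\u{a}dulescu, \emph{Recent developments in problems with nonstandard growth and nonuniform ellipticity}, J. Math. Anal. Appl. 501 (2021), 125197.

\bibitem{Sta} G. Stampacchia, \emph{On some regular multiple integral problems in the calculus of variations}, Comm. Pure Appl. Math. 16 (1963), 383--421.

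\end{thebibliography}

\end{document}
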